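\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\pa}{\mathbf{a}}
\newcommand{\pc}{\mathbf{c}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\pq}{\mathbf{q}}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{mainth}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

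\title{The Ax--Schanuel theorem for B\"ottcher coordinates in polynomial dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F10; Secondary 11J91, 30D05, 37P05}
\keywords{Ax--Schanuel theorem, B\"ottcher coordinate, Schr\"oder equation, functional transcendence, harmonic measure}

\begin{abstract}
We prove the Ax--Schanuel inequality for the B\"ottcher coordinate of every non-exceptional complex polynomial. This settles a conjecture of Saleh, who proved it for algebraic arguments when the Julia set is disconnected. The Ax--Lindemann--Weierstrass theorem and the classification of bialgebraic sets follow, with no assumption on the Julia set. The proof follows an intersection of excess dimension to the Julia set, shows that it has a regular boundary there, and then compares normalized second derivatives in Schr\"oder coordinates at repelling periodic points.
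\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a complex polynomial $f$ of degree $d\ge2$. Write $K$ for its filled-in Julia set, $J=\partial K$ for its Julia set, $\Omega=\bC\setminus K$, and $\mu$ for the harmonic measure of $K$. A \emph{B\"ottcher coordinate} of $f$ is a univalent map $\Psi:\bD_R=\{|z|<R\}\to\bP^1$ with
\begin{gather*}
\Psi(0)=\infty,\qquad \Psi(z^d)=f(\Psi(z)).
\end{gather*}
The largest possible $R\le1$ equals $1$ exactly when $J$ is connected. Throughout, $f$ is \emph{non-exceptional}: it is not affinely conjugate to $z^d$, to a Chebyshev polynomial, or to the negative of a Chebyshev polynomial. Becker and Bergweiler \cite{BB} proved that $\Psi$ is then transcendental.

A \emph{special curve} is an irreducible algebraic curve in $\bC^2$ that is preperiodic under $(f,f)$ and is neither a horizontal nor a vertical line. There are only countably many, because each contains infinitely many of the countably many preperiodic points. They account for relations such as $\Psi(z^d)=f(\Psi(z))$. Following \cite{Saleh}, a subvariety of $\bC^n$ is \emph{$f$-special} if, up to the order of the coordinates, it is the product of a point and a variety preperiodic under $(f,\dots,f)$.

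Algebraic relations between B\"ottcher coordinates at monomial arguments were studied by Nguyen \cite{Nguyen}, Pakovich \cite{Pakovich}, Schmidt \cite{Schmidt}, and Saleh and Yap \cite{SY}. In analogy with Ax's theorem on the exponential function \cite{Ax}, Saleh conjectured an Ax--Schanuel inequality for $\Psi$ at arbitrary holomorphic arguments \cite[Conjecture 1.12]{Saleh}. He proved it when $J$ is disconnected and the arguments parametrize an algebraic variety \cite[Theorem 1.15]{Saleh}. For connected $J$, he classified the bialgebraic sets under the assumption that $J$ has a non-degenerate locally connected model \cite[Theorem 1.1]{Saleh}. This assumption fails, for instance, for quadratic polynomials with a Cremer fixed point.

Our main result proves the conjecture in full.

\begin{mainth}\label{th:AS}
Let $z_1,\dots,z_n:M\to\bD_R\setminus\{0\}$ be non-constant holomorphic functions on a connected complex manifold. Suppose that no pair $(\Psi(z_i),\Psi(z_j))$, $i\ne j$, takes all its values in a special curve. Then
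\begin{gather*}
\operatorname{trdeg}_{\bC}\bC\bigl(z_1,\dots,z_n,\Psi(z_1),\dots,\Psi(z_n)\bigr)\ge n+\operatorname{rank}(\rd z_1,\dots,\rd z_n).
\end{gather*}
\end{mainth}

The hypotheses hold whenever $(\Psi(z_i))_i$ lies in no proper $f$-special subvariety, which is the assumption in the conjecture. Saleh showed that his conjecture implies the following statement \cite[Conjecture 1.10, Remark 1.11 and Theorem 1.14]{Saleh}.

\begin{corollary}
Let $V\subset\bD_R^n$ be an irreducible local branch of an algebraic variety. Then the Zariski closure of $(\Psi,\dots,\Psi)(V)$ in $\bC^n$ is $f$-special. In particular, if this closure has dimension $\dim V$, then the image of $V$ is a branch of an $f$-special variety.
\end{corollary}

Put $\psi(x):=\Psi(e^{2\pi ix})$. For connected $J$, the proof of Theorem \ref{th:AS} rests on the following separation of the derivatives of $\psi$ near the real axis.

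\begin{mainth}\label{th:diverge}
Suppose that $J$ is connected. Let
\begin{gather*}
u(x)=\log|\psi'(x)|\qquad\text{or}\qquad u(x)=\log\Bigl|\frac{\psi'(px+c)}{\psi'(qx)}\Bigr|,
\end{gather*}
where $p,q\in\bN$, $c\in\bR$, and $x\mapsto(\psi(px+c),\psi(qx))$ does not lie in a special curve. Then $|u(\cdot+is)|\to\infty$ in measure on $[0,1]$ as $s\to+0$.
\end{mainth}

The first case is essentially due to Zdunik \cite{Zdunik}; see also \cite{PUZ}. Our way of detecting special curves resembles a computation in Okuyama's work on the zeros of derivatives of iterates \cite[Theorem 2]{Okuyama}. In an attracting basin, the normalized derivatives $(f^k)^{(t)}/(f^k)'$ converge to $\Phi^{(t)}/\Phi'$, where $\Phi$ solves the Schr\"oder equation. We make a similar computation with $t=2$ at repelling points. The same quantity $\Phi''/\Phi'$ ends the proof for disconnected $J$.

We also adapt some other known arguments. Lemma \ref{lem:algebraic} follows the gluing argument of Inou \cite{Inou} (see also \cite{JX}). The decomposition \eqref{eq:gordin} is of Gordin's type \cite{Gordin}, and the proof of Theorem \ref{th:diverge} uses the principle of Moore and Schmidt that tight cocycles are coboundaries \cite{MS}. The boundary regularity in Section \ref{sec:AS} was suggested by the reflection principle for analytic curves of Shiffman and Alexander \cite{Shiffman,Alexander}.

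\begin{notation}
We write $e(x)=e^{2\pi ix}$, and $f^k$ for the $k$-th iterate of $f$. A real number is \emph{periodic} if it is periodic modulo $1$ under multiplication by $d$. For standard facts on dynamics, boundary values, analytic sets and Brownian motion we refer to \cite{Milnor,Pommerenke,Chirka,Bass}.
\end{notation}

\subsection*{Organization of the article}
Section \ref{sec:diverge} describes $\psi$ in Schr\"oder coordinates and proves Theorem \ref{th:diverge}. Section \ref{sec:AS} derives Theorem \ref{th:AS} from a statement about boundary values, Theorem \ref{th:boundary}, and proves that statement by induction on $n$.

\section{Proof of Theorem \ref{th:diverge}}\label{sec:diverge}

\subsection{B\"ottcher and Schr\"oder functional equations}
In this subsection $J$ may be disconnected. Let $a$ be a repelling fixed point of $f^r$ with multiplier $\rho$. Its \emph{Poincar\'e function} is the entire function $P$ with $P(0)=a$, $P'(0)=1$ and $P(\rho\zeta)=f^r(P(\zeta))$. The local inverse $\Phi=P^{-1}$ solves the Schr\"oder equation $\Phi\circ f^r=\rho\Phi$.

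\begin{lemma}\label{lem:schroeder}
Let $y(t)=\psi(pt+c)$ with $p\in\bN$ and $c\in\bQ$, continued downwards along vertical lines. Choose $k_0$ such that $d^{k_0}c$ is periodic. The following holds for all periodic $t_0$, with finitely many exceptions modulo $1$.

Let $D=d^r>1$ fix $t_0$ and $d^{k_0}c$ modulo $1$. There are a repelling fixed point $a$ of $f^r$, with $\rho$ and $P$ as above, a univalent germ $Q$ at $0$ with $f^{k_0}\circ Q=P$, and a locally univalent function $\eta$ on a sector around the positive imaginary axis, such that for small $w$ in this sector
\begin{gather}
y(t_0+w)=Q(\eta(w)),\qquad \eta(Dw)=\rho\,\eta(w).\label{eq:eta}
\end{gather}
Each $a$ arises from only finitely many $t_0$ modulo $1$. Moreover, for every $t_1\in t_0+\bZ[1/d]$,
\begin{gather}
w\,\frac{y''}{y'}(t_1+w)=w\,\frac{\eta''}{\eta'}(w)+o(1)\quad\text{as }w\to0\text{ in the sector}.\label{eq:second}
\end{gather}
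\end{lemma}

\begin{proof}
Only finitely many cycles of external rays contain the tail of a critical orbit. Every other periodic ray is smooth and lands at a repelling or parabolic periodic point. Periodic rays with the same landing point have the same period, since $f$ preserves their cyclic order \cite[\S18]{Milnor}. So, with finitely many exceptions, the ray of angle $d^{k_0}(pt_0+c)$ lands at a repelling point $a$, and neither the ray nor $a$ meets a forward critical orbit.

Put $\eta(w):=\Phi(f^{k_0}(y(t_0+w)))$. This gives \eqref{eq:eta} on a thin closed sector. For $t_1\in t_0+\bZ[1/d]$ and large $k$ we have $f^{k_0+kr}(y(t_1+w))=P(\rho^k\eta(w))$. Hence $y(t_1+w)=Q_1(\eta(w))$ for some univalent germ $Q_1$, and
\begin{gather*}
w\,\frac{y''}{y'}(t_1+w)=w\,\frac{\eta''}{\eta'}(w)+w\eta'(w)\,\frac{Q_1''}{Q_1'}(\eta(w)).
\end{gather*}
The last term tends to $0$, because $w\eta'(w)$ is divided by $\rho$ when $w$ is divided by $D$.
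\end{proof}

\begin{lemma}\label{lem:algebraic}
Let $p_1,p_2\in\bN$ and $c_1,c_2\in\bQ$. Suppose that some analytic continuation of the curve $(\psi(p_1t+c_1),\psi(p_2t+c_2))$ shares a germ with a non-constant entire curve $\bC\to\bC^2$. Then it lies in a special curve.
\end{lemma}

\begin{proof}
The components of the preimage of a special curve under $(f,f)$ are special. So we may replace the curve by a forward image, and assume that $D=d^r>1$ fixes $c_1$ and $c_2$ modulo $1$. Let $Y$ be the Riemann surface of all irreducible curve germs in $\bP^1\times\bP^1$ obtained from it by analytic continuation. It contains the germ $o$ at $t=i\infty$, where both coordinates $y_1,y_2$ have poles. The map $(f^r,f^r)$ induces a holomorphic map $F:Y\to Y$ that fixes $o$ and whose fibers have at most $D^2$ points.

The entire curve lifts to $Y$ and omits all poles of $y_1$ and $y_2$. Thus $Y\setminus\{o\}$ is isomorphic to $\bC$ or to $\bC^*$. In the first case $Y$ is compact. In the second case $Y=\bC$ with $o=0$, and $0$ is the only pole by Picard's theorem. Then $F$ is a polynomial with $F^{-1}(0)=\{0\}$, and comparing pole orders gives $F(\zeta)=b\zeta^D$. The equations $y_i(b\zeta^D)=f^r(y_i(\zeta))$ show that $y_i$ grows polynomially at $\infty$, so $y_i$ is rational. In both cases $(y_1,y_2)$ lies in an irreducible algebraic curve, and this curve is invariant under $(f^r,f^r)$.
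\end{proof}

\subsection{Preparatory computations}
For the rest of this section $J$ is connected. Write $\Psi(z)=b/z+O(1)$ and, with $z=e(x)$,
\begin{gather*}
L(x):=\log\bigl(-z^2\Psi'(z)/b\bigr)=\sum_{m\ge1}a_me(mx).
\end{gather*}
Near the real axis $\log|\psi'|=\re L+O(1)$, and Koebe's theorem gives
\begin{gather}
L'(x)=O(1/\im x),\qquad L''(x)=O(1/(\im x)^2).\label{eq:bloch}
\end{gather}

Let $\cD$ be the space of series $g=\sum_{m\ge1}g_me(mx)$ with $\sum_{m\le N}m|g_m|^2=O(\log2N)$. Equivalently, the integral of $|g'|^2$ over $[0,1]+i[s,1]$ is $O(\log(1/s))$ as $s\to0$. This space is stable under $x\mapsto px+c$ for $p\in\bN$ and $c\in\bR$. Differentiating the B\"ottcher equation gives
\begin{gather*}
L(dx)-L(x)=\sum_{f'(\kappa)=0}\log\bigl(z(\Psi(z)-\kappa)/b\bigr).
\end{gather*}
Each $1/(\Psi-\kappa)$ is univalent on $\bD_1$. By the growth theorem, $\psi-\kappa$ maps $[0,1)+i[s,1]$ injectively into an annulus $\{C^{-1}s^2<|y|<C\}$, whose logarithmic area is $O(\log(1/s))$. Hence $L(dx)-L(x)\in\cD$.

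Now let $g=\sum_{m\ge1}g_me(mx)$ satisfy $\theta(x):=g(Dx)-g(x)\in\cD$ for an integer $D>1$. Then $g_m-g_{mD}=\theta_{mD}$. So $g_m^\infty:=\lim_kg_{mD^k}$ exists, and $g_m-g^\infty_m=\sum_{l\ge1}\theta_{mD^l}$. Since $\sum_{m\le N}m|\theta_{mD^l}|^2=O(D^{-l}\log(2ND^l))$, Minkowski's inequality yields
\begin{gather}
g-\sum_{m\ge1}g_m^\infty e(mx)\in\cD.\label{eq:gordin}
\end{gather}
Apply this to $L$ and put $A_m:=\lim_ka_{md^k}$. Then $A_{dm}=A_m$, and $a_m=-\theta_m$ if $d\nmid m$. Therefore
\begin{gather}
\sum_m|a_m-A_m|^2<\infty,\qquad\sum_{d\nmid m}|A_m|^2\log2m<\infty.\label{eq:A}
\end{gather}
We have $\sum_{l\ge0}|e(md^{l-k})-1|^2=O(\log2m)$ uniformly in $k$. So Parseval's identity gives, in $L^2[0,1]$,
\begin{gather}
\|L(\cdot+is)\|^2=O(\log(1/s)),\qquad\sup_{k,s}\|L(\cdot+d^{-k}+is)-L(\cdot+is)\|<\infty.\label{eq:L2}
\end{gather}

\begin{lemma}\label{lem:nonzero}
Let $g(x)=L(x)$ or $g(x)=L(px+c)-L(qx)$, with $p,q,c$ as in Theorem \ref{th:diverge}. Then for some $m\in\bN$ the sequence $(g_{md^k})_k$ does not tend to $0$. In particular, some $A_m$ is non-zero.
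\end{lemma}

\begin{proof}
Suppose that all these sequences tend to $0$.

First let $g=L$. Then $g\in\cD$ by \eqref{eq:gordin}. Apply Lemma \ref{lem:schroeder} to $y=\psi$ with $k_0=0$, and put $\chi(w):=w\eta''(w)/\eta'(w)$. Then $\chi(Dw)=\chi(w)$, and by \eqref{eq:second}
\begin{gather}
wg'(t_1+w)=\chi(w)+o(1)\quad\text{for every }t_1\in t_0+\bZ[1/d].\label{eq:chi}
\end{gather}
If $\chi\not\equiv0$, a small sector at each $t_1$ contributes $(\beta+o(1))\log(1/s)$ to the integral of $|g'|^2$ over $\{\im x>s\}$, with the same $\beta>0$. There are infinitely many $t_1$ in $(0,1)$, which contradicts $g\in\cD$. So $\eta$ is linear, and $\psi(t_0+w)=P(\eta(w))$ is entire. Then $\Psi$ extends to $\bC^*$. It grows polynomially by the B\"ottcher equation, so it is rational, contrary to \cite{BB}.

Next let $g(x)=L(px+c)-L(qx)$. Then $g_m=a_{m/p}e(cm/p)-a_{m/q}$, where $a$ vanishes at non-integers. Choose $m_0$ with $A_{m_0}\ne0$. Taking $m=pm_0d^k$ shows that $e(cm_0d^k)$ converges. An orbit of $z\mapsto z^d$ on the unit circle converges only if it is eventually fixed, so $c\in\bQ$. Choose $k_0$ and $D=d^r$ with $(D-1)d^{k_0}c\in\bZ$. Modulo $\cD$,
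\begin{gather*}
L(pDx+c)\equiv L(d^{k_0}(pDx+c))=L(Dd^{k_0}(px+c))\equiv L(px+c).
\end{gather*}
Thus $g(Dx)-g(x)\in\cD$, and $g\in\cD$ by \eqref{eq:gordin}.

Apply Lemma \ref{lem:schroeder} to $y_1=\psi(pt+c)$ and $y_2=\psi(qt)$ with common $k_0$, $t_0$ and $D$. Then \eqref{eq:chi} holds with $\chi=w(\eta_1''/\eta_1'-\eta_2''/\eta_2')$. As before $\chi\equiv0$, so $\eta_1=b'\eta_2$ for a constant $b'$. The curve $(f^{k_0}(y_1),f^{k_0}(y_2))$ therefore shares a germ with $\zeta\mapsto(P_1(b'\zeta),P_2(\zeta))$. By Lemma \ref{lem:algebraic} it lies in a special curve. Then so does $(y_1,y_2)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:diverge}]
We may replace $u$ by $\re g$, with $g$ as in Lemma \ref{lem:nonzero}. Suppose that for some $M\ge1$ and $s_\nu\to0$ the sets $\{\xi\in[0,1]:|u(\xi+is_\nu)|\le M\}$ have measure bounded below. Let $b(\tau,\xi)$ be a weak-$*$ limit of $e^{i\tau u(\xi+is_\nu)}$ in $L^\infty([-1,1]\times\bR/\bZ)$. The Fourier transform of $(1-M|\tau|)^+$ is non-negative, and it is positive on $[-M,M]$. Testing against this function shows that $b\ne0$.

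By \eqref{eq:L2}, the functions $u(\cdot+d^{-k})-u$ have boundary values $U_k$ in $L^2$, with bounded norms. Passing to the limit,
\begin{gather*}
b(\tau,\xi+d^{-k})=e^{i\tau U_k(\xi)}b(\tau,\xi).
\end{gather*}
So $|b|$ depends only on $\tau$. Translations are continuous in $L^1$, hence
\begin{gather*}
\int_0^1\!\!\int_{-1}^1|b|(\tau)\bigl(1-\cos(\tau U_k(\xi))\bigr)\,\rd\tau\,\rd\xi\to0\quad\text{as }k\to\infty.
\end{gather*}
As a function of $U_k(\xi)$, the inner integral is bounded below outside any neighborhood of $0$, by continuity and the Riemann--Lebesgue lemma. Thus $U_k\to0$ in measure, and then in $L^1$. The Fourier coefficient of $U_{k+l}$ at $md^k$ is $\frac12g_{md^k}(e(md^{-l})-1)$. Choosing $d^l>m$ gives $g_{md^k}\to0$ for every $m$. This contradicts Lemma \ref{lem:nonzero}.
\end{proof}

\section{Proof of Theorem \ref{th:AS}}\label{sec:AS}

Let $G$ be the Green function of $K$, extended by $0$ on $K$ and normalized by $G(\psi(x))=\im x$. Let $\omega$ be the holomorphic form on $\Omega$ with $\im\omega=\rd G$. Then $f^*\omega=d\cdot\omega$ and $\psi^*\omega=\rd x$.

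The equation $\rd x=\omega(y)$ foliates $\bC\times\Omega$. The leaves are coverings of $\Omega$, translations in $x$ permute them transitively, and one of them contains the graph of $\psi$. Let $\cL$ be the disjoint union of the leaves, each with its own topology as a Riemann surface. A path in a leaf that converges in $\bC\times\Omega$ also converges in the leaf. If $J$ is connected, the leaves are closed in $\bC\times\Omega$.

For $\pq=(x_i,y_i)_{i}\in\bC^{2n}$ put
\begin{gather*}
v_i:=G(y_i),\qquad h:=v_1+\dots+v_n,\qquad\pi_I(\pq)=\pq_I:=(x_i,y_i)_{i\in I}.
\end{gather*}
The \emph{type} of $\pq$ is $\{i:y_i\in J\}$. We call $\pq$ \emph{full} if its type is $\{1,\dots,n\}$, and \emph{mixed} if its type is a non-empty proper subset. Let $\cS$ be the set where some $(y_i,y_j)$, $i\neq j$, lies on a special curve. It is a countable union of hypersurfaces.

An \emph{integral germ} is an irreducible analytic germ in $\cL^n$. An \emph{integral curve} is a non-constant holomorphic map from a connected Riemann surface to $\cL^n$. Either is \emph{free} if it is not contained in $\cS$ and no $y_i$ is constant on it. Coordinate projections $\pi_I$ preserve freeness.

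Run a Brownian motion on an integral curve until its lifetime. It is transient, since $v_i$ is positive and harmonic and some $v_i$ is non-constant. By conformal invariance, $x_i$ and $y_i$ are time-changed planar Brownian motions. They remain in a half-plane and in $\Omega$ respectively, since $\im x_i-v_i$ is constant. The domain $\Omega$ is regular for the Dirichlet problem, and points are polar. This gives the following standard facts.

\begin{itemize}
\item[(B1)] Almost surely the path converges in $\bC^{2n}$ to an \emph{exit point}. On $J$, the law of its coordinate $y_i$ is absolutely continuous with respect to $\mu$.
\item[(B2)] Let $F$ be holomorphic on an open subset of the surface. Almost surely, if the tail of the path lies in this subset and $F\to0$ along it, then $F\equiv0$ near the tail.
\item[(B3)] Start at $\pa$. The probability that $x_i$ ever moves by $\delta$ is $O(v_i(\pa)/\delta)$. The probability that $y_i$ ever moves by $\delta$ tends to $0$ with $v_i(\pa)$. Both bounds are independent of the curve.
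\end{itemize}

A point $\pa\in\cL^n$ is \emph{deep} in an open set $U$ if $U=\bC^{2n}$, or if the bounds in (B3) keep the path in a compact subset of $U$ with probability at least $1/2$. All points of $\cL^n$ close enough to a full point of $U$ are deep in $U$. On the normalization of a closed curve in $U\cap\cL^n$, a path from a deep point has, with positive probability, an exit point in $U$ of non-empty type.

\begin{mainth}\label{th:boundary}
Let $Z\subset\bC^{2n}$ be a countable union of locally closed complex submanifolds of dimension at most $n$. Then the exit point of a free integral curve in $\cL^n$ is almost surely not a full point of $Z$.
\end{mainth}

\subsection{A dimension count}

\begin{lemma}\label{lem:count}
Assume Theorem \ref{th:boundary} for at most $m$ factors. Let $\pa$ be deep in $U=\prod_{i=1}^mU_i$. For $I\subset\{1,\dots,m\}$, let $Z^I$ be a closed analytic subset of $\prod_{i\in I}U_i$ that is smooth at $\pa_I$. Suppose that for $I'\subset I$ the projection induces a submersion $(Z^I,\pa_I)\to(Z^{I'},\pa_{I'})$. Put $Z=Z^{\{1,\dots,m\}}$. Then every free integral germ $A\subset Z$ at $\pa$ satisfies $\dim_\pa Z\ge\dim A+m$.
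\end{lemma}

\begin{proof}
We use induction on $m$. We may assume that $A$ is a component of the germ of $Z\cap\cL^m$. Put $k=\dim A$. For $T\ne\emptyset$ with complement $I$, let $A_T$ be an irreducible component of $Z\cap((\bC^2)^T\times\cL^I)$ containing $A$. A local branch of $A_T$ containing $A$ is the preimage, under the submersion $\pi_I$, of a free integral germ in $Z^I$. By induction,
\begin{gather}
\dim A_T\le\dim_\pa Z-|I|.\label{eq:AT}
\end{gather}

Take a very general affine subspace $\Pi\ni\pa$ of codimension $k-1$. It meets $A$ and all the $A_T$ properly at $\pa$. Near $\pa$, it meets each of the following countably many proper subgerms of $A$ only in $\pa$: the intersections of $A$ with the other components of $Z\cap\cL^m$, with the hypersurfaces in $\cS$, and with $\{y_i=y_i(\pa)\}$. So a branch of $A\cap\Pi$ extends to a closed free curve in $U\cap\cL^m$.

For some $T\ne\emptyset$, the exit point of this curve lies in $U$ and has type $T$ with positive probability. The curve lies in a component of $A_T\cap\Pi$ of dimension $\dim A_T-k+1$, and so do these exit points. Theorem \ref{th:boundary}, applied to the projections under $\pi_T$, gives $\dim A_T-k+1\ge|T|+1$. Combine this with \eqref{eq:AT}.
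\end{proof}

Theorem \ref{th:AS} follows from Theorem \ref{th:boundary}. Indeed, let $V^I$ be the Zariski closure of the image of $(z_i,\Psi(z_i))_{i\in I}$, and let $Z^I\subset(\bC^2)^I$ be its preimage under $z_i=e(x_i)$. At a general point of $M$, the map $(z_i)_i$ has constant rank, all $V^I$ are smooth, and the projections between them are submersions. The image of $M$ lifts there to a free integral germ. Lemma \ref{lem:count} with $U=\bC^{2n}$ gives the required inequality.

\subsection{Observations on a minimal counterexample}\label{sec:minimal}
Suppose that Theorem \ref{th:boundary} fails, and take the least $n$ for which it does.

Call $(Z,\pp_0)$ \emph{regular} if $Z$ is a submanifold, $\pp_0\in Z$ is full, $Z$ contains free integral germs arbitrarily near $\pp_0$, and the projection of $Z$ to every subset of the $2n$ coordinates has constant rank near $\pp_0$. The local images $Z^I=\pi_I(Z)$ are then closed submanifolds in the factors of a small product neighborhood $U$ of $\pp_0$. In a smaller neighborhood $U'$, the projections between the $Z^I$ are submersions and all points of $\cL^n$ are deep in $U$.

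\begin{lemma}\label{lem:regular}
Let $(Z,\pp_0)$ be regular with $\dim Z\le n+1$, and let $U'$ be small.
\begin{enumerate}
\item[(i)] Let $T\ne\emptyset$ have complement $I$. A curve germ in $Z\cap U'\cap((\bC^2)^T\times\cL^I)$ on which $\pi_T$ is constant lies in $\cS$.
\item[(ii)] Every integral germ in $Z\cap U'$ of dimension at least $2$ lies in $\cS$.
\item[(iii)] If $\dim Z\le n$, the exit point of a free integral curve in $Z\cap U'$ is almost surely not a mixed point of $U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Enlarge $T$ so that it contains every $i$ with $y_i$ constant. If the germ is not in $\cS$, its projection to $\cL^I$ is free. Lemma \ref{lem:count} applies to $Z^T$, which contains free germs. It also applies to the fiber of $Z\to Z^T$ containing our curve. Hence $\dim Z\ge(|T|+1)+(|I|+1)=n+2$, a contradiction.

(ii) Through each point of such a germ passes a curve with $(x_1,y_1)$ constant. Apply (i).

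(iii) Let $T$ be a non-empty proper subset. The curve and its exit points of type $T$ lie in a set $A_T$ as in the proof of Lemma \ref{lem:count}. The bound \eqref{eq:AT} uses only $|I|<n$ factors and gives $\dim A_T\le|T|$. Apply Theorem \ref{th:boundary} to $\pi_T(A_T)$.
\end{proof}

Now fix a connected counterexample $Z$ of least dimension. By minimality, full exit points of free integral curves almost surely avoid any given analytic subset of $Z$ of lower dimension. Together with (B2), this provides a point $\pp_0$ such that $(Z,\pp_0)$ is regular. We replace $Z$ by $Z\cap U'$, which we take to be connected.

By (ii), each free integral germ in $Z$ extends to a closed curve in $U'\cap\cL^n$. By (iii), the exit points of this curve in $U'$ are almost surely full. Minimality therefore gives the following.

\begin{itemize}
\item[(M)] Let $O\subset U'$ be open, with $Z\cap O$ connected. A closed analytic subset of $Z\cap O$ that contains a free integral germ at a point deep in $O$ is all of $Z\cap O$.
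\end{itemize}

If $J$ is connected, put $\fg=0$. Otherwise let $\fg$ be the space of constant vector fields $\sum a_i\partial/\partial x_i$ tangent to $Z$. We choose $U'$ to be the product of a ball in $\fg$ and an open set in a complementary subspace, so that $Z$ is a product too.

\begin{lemma}\label{lem:closed}
There is an irreducible curve $X\subset Z/\fg$, closed in $(U'\cap(\bC\times\Omega)^n)/\fg$, that contains the image of a free integral germ at a point deep in $U'$.
\end{lemma}

\begin{proof}
If $J$ is connected, the leaves are closed and this follows from (ii). Let $J$ be disconnected.

Locally the leaves are the fibers of $\pc:=(x_i-\int^{y_i}\omega)_i$. Consider the points of $Z\cap(\bC\times\Omega)^n$ that are not isolated in their fiber of $\pc|_Z$. By the Cartan--Remmert theorem they form a closed analytic set in the usual topology. This set is $\fg$-invariant. Let $\widehat X$ be an irreducible component of it containing a free germ very near $\pp_0$. It suffices to prove $\dim\widehat X\le1+\dim\fg$, for then $X=\widehat X/\fg$ works.

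Take a very general point $\pa\in\widehat X$ near that germ, and normalize $\pc(\pa)=0$. By (i) and (ii), the fibers of $\pc|_{\widehat X}$ near $\pa$ are curves, and the fiber $X_0$ through $\pa$ is free.

We claim that $y=(y_i)_i$ has rank $1$ on $\widehat X$. If not, there is a family of fibers $X_\tau\subset\{\pc=\pc(\tau)\}$, with $\tau$ in a disk $\Delta$, that sweeps out a surface on which $y$ has rank $2$. Define
\begin{gather*}
\Theta:Z\times\Delta\to\bC^{2n},\qquad\Theta(x,y,\tau):=(x-\pc(\tau),y).
\end{gather*}
This map sends all the $X_\tau\times\{\tau\}$ into one leaf. Let $B$ be an irreducible component, containing them, of the preimage of this leaf. Then $y$ has generic rank at least $2$ on $B$, and $\Theta(B)\not\subset\cS$. Also, $B$ contains $X_\tau'\times\{\tau\}$, where $X'_\tau$ is the closed curve in $U'\cap\cL^n$ extending $X_\tau$.

For general $\tau$, minimality gives a full exit point $\pp'$ of $X_\tau'$ such that $\Theta$ and all its coordinate projections have constant rank near $(\pp',\tau)$. The local image of $\Theta$, with the point $\Theta(\pp',\tau)$, is regular of dimension at most $n+1$. Arbitrarily near this point, it contains integral germs from $\Theta(B)$ that have dimension at least $2$ and are not in $\cS$. This contradicts (ii), and the claim follows.

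So all fibers near $\pa$ lie over the same curve $y(X_0)$, and $\widehat X=X_0+\pc(\widehat X)$ near $\pa$. A vector tangent to $\pc(\widehat X)$ at $0$ thus defines a constant field tangent to $Z$ along $X_0$. By (M) it belongs to $\fg$. Hence $\dim\widehat X\le1+\dim\fg$.
\end{proof}

We identify $X$ with its normalization. Integrating the forms $y_i^*\omega$ lifts its universal covering to a free integral curve, uniquely up to $\fg$. We lift Brownian paths on $X$ in this way. When points of $X$ converge modulo $\fg$, we choose convergent lifts.

\begin{lemma}\label{lem:green}
Let $\pa_\nu\in X$ tend to a full point $\pp\in Z\setminus\cS$. Suppose that for each small $\delta>0$ and all large $\nu$, the path from $\pa_\nu$ leaves the $\delta$-ball around $\pp$ with probability at most $C_\delta h(\pa_\nu)$. Then $h(\pa_\nu)=O(g(\pa_\nu))$ for every positive superharmonic function $g$ on $X$.
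\end{lemma}

\begin{proof}
We first show that every mixed limit point $\pq\in U'$ of $X$ lies in $\cS$. Let $T$ be its type and $I$ the complement, and suppose $\pq\notin\cS$. By (i), $\pq$ is isolated in its fiber of $(\pi_T,\pc_I)|_Z$. So on a small sphere around $\pq$ in $Z$, this map stays away from its value at $\pq$. Start a path on $X$ very near $\pq$. Inside the sphere $\pc_I$ is constant along it, and by (B3) $\pi_T$ hardly moves, with probability close to $1$. Then the path never reaches the sphere, and its exit point is mixed. This contradicts (iii).

Fix a small $\delta$ and put $\varepsilon=1/(2C_\delta)$. Stop the path from $\pa_\nu$ when it reaches $\{h=\varepsilon\}$ or leaves the $\delta$-ball. If neither happens, then $h\to0$ almost surely by (iii). Let $m_\nu$ be $\varepsilon/h(\pa_\nu)$ times the law of the stopping point, restricted to $\{h=\varepsilon\}$. Optional stopping for the harmonic function $h$ shows that $m_\nu$ has mass between $1/2$ and $1$. It suffices to treat a subsequence along which $m_\nu$ converges weakly to a measure $m$ on $\overline X\cap\{h=\varepsilon\}$.

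Let $\{F=0\}$ be one of the hypersurfaces in $\cS$, with $|F|\le1$ on the $\delta$-ball. Since $F(\pp)\ne0$, the function $|F|$ is bounded below on some closed $\delta'$-ball. To reach $\{|F|<\sigma\}$ for small $\sigma$, the path must first leave this ball, which has probability at most $C_{\delta'}h(\pa_\nu)$. As $-\log|F|$ is non-negative and superharmonic, the conditional probability of then reaching $\{|F|<\sigma\}$ before it is stopped is $O(1/\log(1/\sigma))$. Hence $m(\{F=0\})=0$.

Thus $m(\cS)=0$, and $m$ is carried by $X$. So some compact subset of $X$ has $m_\nu$-measure bounded below. The lemma follows from $g(\pa_\nu)\ge\varepsilon^{-1}h(\pa_\nu)\int g\,\rd m_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:boundary}]
We derive a contradiction from the existence of $Z$ and $X$. By (B2) and (iii), the exit point of $X$ is a full point of $Z\setminus\cS$ with positive probability.

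A \emph{circuit} is a minimal set of coordinate functions whose differentials are dependent on $Z$. Since all ranks are constant, the coefficients of the linear relation between these differentials vanish nowhere.

\subsection*{The case of connected $J$}
Translating in $x$, we may assume that $y_i=\psi(x_i)$ and $v_i=\im x_i$ on $X$.

\emph{Step 1: removing the set where $\psi$ oscillates.} Work over a bounded interval containing all $\re x_i$ in its interior. Call a dyadic interval $Q$ \emph{bad} if $|Q|\le\ell$ and the image under $\psi$ of $Q+i[|Q|/2,|Q|]$ has diameter greater than $|Q|^{1/6}$. By Koebe's theorem, the squares of these diameters are comparable to the areas of the images. Hence $\sum_{\rm bad}|Q|^{1/3}\to0$ as $\ell\to0$.

For $a\in\bR$ and $r>0$ put $\beta_{a,r}(x):=\log\frac{x-a-r}{x-a+r}$. On the upper half-plane, $\im\beta_{a,r}$ lies in $(0,\pi)$ and exceeds $\pi/2$ exactly when $|x-a|<r$. Let $a_Q$ be the center of $Q$, and put
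\begin{gather*}
\beta:=\sum_{\rm bad}\beta_{a_Q,2|Q|},\quad\beta^*:=\sum_{\rm bad}\beta_{a_Q,|Q|^{1/3}},\quad H:=\sum_i\im\beta(x_i),\quad H^*:=\sum_i\im\beta^*(x_i).
\end{gather*}
If $\im\beta(x)<1$, the vertical line above $x$ meets no bad rectangle. So $\psi$ is uniformly continuous on $\{\im\beta<1\}$ over our interval, near the real axis. If $\im\beta^*(x)<1$, then $|x-a_Q|>|Q|^{1/3}$ for all bad $Q$. For small $\ell$ this gives $|\beta(x)|\le1$ and $\im\beta(x)\le\frac14\im x$.

For small $\ell$, the positive harmonic function $H^*$ is as small as we like at the starting point. So some path has $H^*<1/2$ throughout and ends at a full point $\pp\in Z\setminus\cS$. Put $\xi=x(\pp)\in\bR^n$, and let $\pa_\nu\to\pp$ along this path.

Every sequence in $X\cap\{H\le h\}$ with $x\to\xi$ tends to $\pp$ and satisfies the hypothesis of Lemma \ref{lem:green}. Indeed, to leave a ball around $\pp$, a path must reach $\{H\ge1\}$ or move a definite distance in $x$, and both events have probability $O(h)$. Taking $g=v_j$, we find a small $\delta>0$ such that
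\begin{gather}
v_j\asymp h\quad\text{for all }j\quad\text{on }X\cap\{H\le h,\ \max_i|x_i-\xi_i|\le\delta\},\label{eq:comparable}
\end{gather}
and such that this set is relatively compact in $Z$.

\emph{Step 2: a parametrization with angular derivatives.} Choose $\kappa>0$ so small that $\kappa(\pi-\im\beta_{\xi_i,\delta}(x))\le\frac14\im x$ for $|x-\xi_i|\le\delta/2$. On $X$ put
\begin{gather*}
\phi:=\sum_j\bigl(x_j-\beta(x_j)-\kappa(i\pi-\beta_{\xi_j,\delta}(x_j))\bigr),\qquad\widetilde H:=H^*+\sum_j\bigl(\pi-\im\beta_{\xi_j,\delta/2}(x_j)\bigr).
\end{gather*}
Then $\im\phi\le h$ everywhere, and $\im\phi\ge h/2$ where $\widetilde H<1$. Along a subsequence, $\widetilde H(\pa_\nu)<2/3$ and $\phi(\pa_\nu)\to t^*\in\bR$. In particular $\phi$ is non-constant.

Choose $\varepsilon<\kappa$ such that $\phi\ne t^*$ on $\{h=\varepsilon\}$. The set $\{\im\phi\ge0,\ h\le\varepsilon\}$ lies in the set in \eqref{eq:comparable}. So its part with $h\ge\varepsilon'$ is compact in $X$ for each $\varepsilon'>0$. Hence, for a small upper half-disk $\Delta$ centered at $t^*$, the map
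\begin{gather*}
\phi:\phi^{-1}(\Delta)\cap\{h<\varepsilon\}\to\Delta
\end{gather*}
is a finite branched covering. Its domain contains $\pa_\nu$ for large $\nu$.

The discriminant of a general linear form in $x$ is a bounded non-zero holomorphic function on $\Delta$. It has non-zero angular limits almost everywhere. So the covering is trivial over a truncated cone at almost every point of the diameter. Symmetric functions show that a bounded holomorphic function has angular limits almost everywhere on each sheet. The same then holds for $\widetilde H$, since $e^{-\widetilde H}$ is the modulus of such a function.

The minimum of $\widetilde H$ over the fibers is positive and superharmonic on $\Delta$, and it is less than $2/3$ at $\phi(\pa_\nu)$. Its angular limits therefore cannot be at least $1$ almost everywhere on the diameter. By Egorov's theorem we obtain a compact set $E\subset\bR$ of positive length, a simply connected domain
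\begin{gather*}
\cT:=\{t+is:\dist(t,E)<s<s_0\},
\end{gather*}
and a sheet over $\cT$ on which $\widetilde H<1$. Regard the $x_j$ as functions on $\cT$. Then $\im x_j(t+is)\asymp s$ by \eqref{eq:comparable}.

At a density point of $E$, the domain $\cT$ contains truncated cones of every aperture, and $x_j'$ is bounded in each of them. By the local Fatou theorem, at almost every $t\in E$ the functions $x_j$ and $x_j'$ have angular limits $\xi_j(t)\in\bR$ and $\lambda_j(t)>0$. Shrinking $E$ and $s_0$, we may assume that each $x_j'$ is uniformly close to a positive constant on $\cT$. Then $\xi_j$ is bi-Lipschitz on $E$. By \eqref{eq:bloch}, the functions $u_j:=\re L(x_j)$ satisfy
\begin{gather}
|\nabla u_j|=O(1/s)\ \text{ on }\cT,\qquad u_j(t+is)=\re L(\xi_j(t)+is)+O(1)\ \text{ for }t\in E.\label{eq:uj}
\end{gather}

\emph{Step 3: separation.} Let $u=u_i$, or $u=u_i-u_j$ with $i\ne j$. We claim that for each $M$, the lengths of the sets
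\begin{gather*}
E_k:=\{t\in E:|u(t+id^{-k})|\le M\}
\end{gather*}
tend to $0$ in Ces\`aro mean.

For $u=u_i$ this follows from Theorem \ref{th:diverge} and \eqref{eq:uj}. Suppose that $\lambda_i/\lambda_j$ is rational on a set of positive length. Privalov's theorem then gives $x_i=(p/q)x_j+c$ with $p,q\in\bN$ and $c\in\bR$. Since $X$ is free, Theorem \ref{th:diverge} applies again. So assume that $\lambda_i/\lambda_j$ is irrational almost everywhere, and put $g:=L(x_i)-L(x_j)$.

Extend $A$ to the positive elements $r$ of $\bZ[1/d]$ by $A_{dr}=A_r$. By \eqref{eq:A}, $\sum_rr^2|A_r|^2e^{-\sigma r}<\infty$ for each $\sigma>0$. Given $\gamma>0$, Parseval's identity and \eqref{eq:A} therefore provide a finite set $\mathcal F$ with
\begin{gather*}
d^{-k}L'(\xi+d^{-k}w)=2\pi i\sum_{r\in\mathcal F}rA_re(rd^k\xi)e(rw)+\varrho_k(\xi,w),\qquad\int_0^1|\varrho_k(\xi,w)|^2\rd\xi\le\gamma,
\end{gather*}
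for large $k$, uniformly for $\im w$ above any prescribed positive bound. By Lemma \ref{lem:nonzero}, we can require $\mathcal F$ to contain a fixed $r_0$ with $A_{r_0}\ne0$.

Let $R_N=[0,N]+i[1,2]$. For almost every $t\in E$ and large $k$, the rectangle $t+d^{-k}R_N$ lies in $\cT$. By \eqref{eq:bloch}, uniformly for $w\in R_N$,
\begin{gather*}
d^{-k}g'(t+d^{-k}w)=\lambda_id^{-k}L'(\xi_i+d^{-k}\lambda_iw)-\lambda_jd^{-k}L'(\xi_j+d^{-k}\lambda_jw)+o(1).
\end{gather*}
The frequencies in $\lambda_i\mathcal F$ and $\lambda_j\mathcal F$ are distinct, and the moduli of their coefficients do not depend on $k$. So for $N\ge N(t,\mathcal F)$, the main terms have mean square over $R_N$ at least a constant $c_0>0$ independent of $t$, $k$ and $\mathcal F$. The remainders have mean square $O(\gamma)$ over $E\times R_N$, uniformly in $N$, because $\xi_i,\xi_j$ are bi-Lipschitz and $\lambda_i,\lambda_j\asymp1$. Given $\varepsilon>0$, choose $\gamma$ small and then $N$ large. For all large $k$ and all $t\in E$ outside a set of length $\varepsilon$, we get
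\begin{gather}
t+d^{-k}R_N\subset\cT\qquad\text{and}\qquad\iint_{t+d^{-k}R_N}|g'|^2\ge c_0N/4.\label{eq:nonflat}
\end{gather}

Put $\varphi:=\sqrt{1+u^2}$, so that $\Delta\varphi=|g'|^2/\varphi^3$. If $t\in E_k$ satisfies \eqref{eq:nonflat}, then $\varphi=O(M+N)$ on the rectangle, by \eqref{eq:uj}. Integrating over $t$,
\begin{gather}
|E_k|\le\varepsilon+C_{M,N}\iint_{\cT\cap\{d^{-k}<s<2d^{-k}\}}s\,\Delta\varphi.\label{eq:Ek}
\end{gather}
The field $s\nabla\varphi$ is bounded and has divergence $s\Delta\varphi+\partial_s\varphi$. The domains $\cT\cap\{s>\sigma\}$ have bounded perimeter. So, as $\sigma\to0$,
\begin{gather*}
\iint_{\cT\cap\{s>\sigma\}}s\,\Delta\varphi\le O(1)+\int_{\dist(t,E)<s_0}\varphi\bigl(t+i\max\{\sigma,\dist(t,E)\}\bigr)\,\rd t=o(\log(1/\sigma)).
\end{gather*}
The last estimate uses \eqref{eq:L2} and \eqref{eq:uj} on $E$, and dominated convergence off $E$. Summing \eqref{eq:Ek} over $k$ proves the claim.

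Thus, for every $M$, there is a point of $\cT$ at which all $|u_i|$ and all $|u_i-u_j|$, $i\neq j$, exceed $M$. On $\cT$ we have $|x_1'|\asymp1$ and $|y_i'|\asymp e^{u_i}$. Since $\dim Z\le n$, the $n+1$ coordinates $x_1,y_1,\dots,y_n$ contain a circuit. For large $M$, one term of its linear relation exceeds the sum of the others in modulus. This is a contradiction.

\subsection*{The case of disconnected $J$}
A \emph{piece} of level $s$ is a component $W$ of $\{G<s\}$. It is simply connected, and its area in the flat metric $|\omega|$ is $s\mu(W)$. For regular $s$, the period of $\omega$ over $\partial W$ is $\pm\mu(W)\ne0$. All periods of $\omega$ lie in $\bZ[1/d]$, as one sees by mapping a loop forward into the range of $\Psi$. The zeros of $\omega$ are the iterated preimages of the escaping critical points.

\emph{Step 1: annuli.} Choose $s_1<s_2$ below the level of an escaping critical point, such that no zero of $\omega$ has $G\in\bigcup_kd^{-k}[s_1,s_2]$. For $y\in J$, let $W_k(y)$ be the piece of level $d^{-k}s_2$ containing $y$, and let $\delta_k(y)\le d-1$ be the degree of $f$ on it. Then
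\begin{gather*}
d\cdot\mu(W_k(y))=\delta_k(y)\,\mu(W_{k-1}(f(y))).
\end{gather*}
So $\mu(W_k)\le(1-1/d)^k$. Since $\delta_k=1$ unless $W_k$ contains a critical point, $\sum_k\int\log\delta_k\,\rd\mu<\infty$. The invariance of $\mu$ and Fatou's lemma give $\liminf_kd^k\mu(W_k(y))<\infty$ for $\mu$-almost every $y$.

For such $y$, infinitely many of the cylinders $W_k(y)\cap\{G>d^{-k}s_1\}$ have modulus bounded below. In particular the $W_k(y)$ shrink to $y$. By (B1), we may consider only paths on $X$ whose exit point $\pp\in Z\setminus\cS$ has all $y_i(\pp)$ of this kind.

\emph{Step 2: $X$ is a graph near $\pp$.} The coordinate $y_i$ leaves a piece of level $s$ with probability at most $v_i/s$. With (B3), this shows that every sequence tending to $\pp$ satisfies the hypothesis of Lemma \ref{lem:green}. Let $g_X$ be a Green function of $X$. On the part of $X$ in a ball $B$ around $\pp$ we obtain
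\begin{gather*}
v_j\asymp h\quad\text{for all }j,\qquad h=O(g_X).
\end{gather*}
By Lindel\"of's principle, the sum of $g_X$ over the fiber of $y_j$ above a point $y$ near $J$ is $O(G(y))$. So each $y_j$ is at most $N_0$-to-one on $X\cap B$, for some $N_0$.

Let $X_s$ be the component of $X\cap B\cap\{v_1<s\}$ containing the tail of the path. We claim that $X_s$ shrinks to $\pp$ as $s\to0$. On $X_s$, each $y_j$ stays in the piece of level $O(s)$ around $y_j(\pp)$. So only $x$ has to be controlled.

These pieces have area $o(s)$, hence $\iint_{X_{2s}}|\rd x_j|^2=o(s)$. By the coarea formula and the Cauchy--Schwarz inequality, some regular level curve $X_{2s}\cap\{v_1=s'\}$, with $s<s'<2s$, has length $o(1)$ in $x$. Its components that bound $X_{s'}$ and meet $\frac34B$ are therefore closed loops. Each covers the boundary of the same piece under $y_1$, so there are at most $N_0$ of them.

Start a path at a point $\pa\in X_{s'}\cap\frac12B$. For a large constant $M$, the probability that $x$ moves by $Ms'$ is at most $v_1(\pa)/(2s')$, by (B3). Optional stopping for $v_1$ shows that some path reaches $\{v_1=s'\}$ before this happens. So $\pa$ is within $o(1)$ of one of the loops. Thus $X_{s'}\cap\frac12B$ is covered by $N_0$ sets of diameter $o(1)$. As $X_{s'}$ is connected and accumulates at $\pp$, the claim follows.

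For small $s$, therefore, $y_1$ is a proper map from $X_s$ onto $W\cap\Omega$, where $W$ is a piece. The discriminant of a general linear form is bounded and non-zero on $W\cap\Omega$. For rational $s$ only countably many such components occur. So by (B2), almost surely the discriminant has a non-zero limit along the path. The other points in the fibers of $y_1$ then stay at a definite distance from the tail of the path, and the degree is $1$ for smaller $s$.

The same argument applies to each $y_j$. We obtain a piece $W\ni y^*:=y_1(\pp)$ and univalent maps
\begin{gather*}
\sigma_j:=y_j\circ y_1^{-1}:W\cap\Omega\to\Omega,\qquad G\circ\sigma_j\asymp G.
\end{gather*}
The boundary of a smaller piece lifts to a closed loop in $X$ with a non-zero vector of periods. Hence $\fg\ne0$. So $y$ has rank less than $n$ on $Z$, and $y_1,\dots,y_n$ contain a circuit.

\emph{Step 3: the maps $\sigma_j$ are affine in $x$.} Fix $\sigma=\sigma_j$. Let $m_k$ and $M_k$ be the infimum and supremum of $G\circ\sigma/G$ on $W_k(y^*)\cap\Omega$. Apply Harnack's inequality to $G\circ\sigma-m_kG$ and $M_kG-G\circ\sigma$ on the core curve of a cylinder from Step 1, and then the maximum principle inside this curve. Each such cylinder reduces $M_k-m_k$ by a fixed factor. Hence $G\circ\sigma/G$ has a limit $\lambda>0$ at $y^*$. Given $\varepsilon>0$, shrink $W$ so that $|G\circ\sigma-\lambda G|\le\varepsilon G$.

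We use three properties of the zeros of $\omega$.
\begin{itemize}
\item Their orders are bounded, since an escaping orbit meets each critical point at most once.
\item In the $f$-invariant metric $|\omega|/G$, each point of $\{0<G\le1\}$ is at bounded distance from a zero. To see this, map the point into a fixed compact set, join the image to a critical point, and lift the path.
\item For each $R$ there is a closed discrete set $\mathcal P\subset\bC$ such that every path between two zeros in $\{R^{-1}\le d^kG\le R\}$ has period in $d^{-k}\mathcal P$. To see this, map the path by $f^{k+O(1)}$ into a fixed compact part of the range of $\Psi$. Its endpoints then lie in a finite set.
\end{itemize}
By the last property, the zeros are uniformly separated in $|\omega|/G$. So near $J$ the domain $\Omega$ is covered by the inner halves of immersed disks $\{|\zeta|<1\}$ on which $\omega=r\,\rd(\zeta^m)$, with $r\asymp G$ and $m$ bounded.

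On the universal covering of $W\cap\Omega$, choose primitives $x_1$ of $\omega$ and $x_j$ of $\sigma^*\omega$. Normalize them so that locally $f^k(y_i)=\psi(d^kx_i)$ for large $k$. The function $\xi:=x_j-\lambda x_1$ satisfies $|\im\xi|\le\varepsilon G$. By Cauchy's estimate in the disks above, $\xi$ varies by $O(\varepsilon G)$ along paths of bounded $|\omega|/G$-length that start in a sufficiently small piece $W'\ni y^*$.

Let $w$ be a zero of $\rd x_1$ reached by such a path. By Rouch\'e's theorem, $\rd x_j$ has a zero $w'$ in the disk centered at $w$, and
\begin{gather*}
c(w):=x_j(w')-\lambda x_1(w)=\xi(w)+O(\varepsilon G(w)).
\end{gather*}
As $\sigma$ is univalent, $\sigma(w')$ is a zero of $\omega$. If $w_1$ and $w_2$ are such zeros at bounded distance, with $G\asymp d^{-k}$, then $d^k(c(w_1)-c(w_2))$ is $O(\varepsilon)$. It also lies in a finite set independent of $k$ and $\varepsilon$, by the third property. For small $\varepsilon$ it therefore vanishes.

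So there is a constant $c$ with $\xi-c=O(G)$ along all paths in $W'\cap\Omega$. By (B2),
\begin{gather*}
x_j=\lambda x_1+c.
\end{gather*}
Comparing periods gives $\lambda\in\bQ$.

We also have $c\in\bQ$. For each escaping critical point $\kappa$, fix $b_\kappa$ with $f^k(\kappa)=\psi(d^kb_\kappa)$ for large $k$. Over a point of $f^{-k}(\kappa)$, a normalized primitive takes values in $d^{-k}b_\kappa+\bQ$. The map $\sigma$ sends zeros to zeros of comparable height. So for some fixed $\kappa$, $\kappa'$ and $l$,
\begin{gather*}
c\in d^{-k}(d^lb_{\kappa'}-\lambda b_\kappa)+\bQ\quad\text{for infinitely many }k.
\end{gather*}
Comparing two values of $k$ shows that the bracket is rational, and hence so is $c$.

\emph{Step 4: Schr\"oder coordinates.} Continue the curve $(\sigma_j)_j$ upwards along a general vertical line until it reaches the range of $\Psi$. By Step 3 it takes the form $y_j(t)=\psi(p_jt+c_j)$ with $p_j\in\bN$ and $c_j\in\bQ$. For $t_0$ in an open interval, the lower part of each smooth ray $s\mapsto(y_j(t_0+is))_j$ lies on the graph of $(\sigma_j)_j$.

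Relabel so that $y_1,\dots,y_m$ is a circuit. Then $m\ge2$, as $X$ is free. Near $\pp$, the image $Z'$ of $Z$ in these coordinates is a graph $y_1=\Xi(y_2,\dots,y_m)$ over a polydisk, and no $\partial_j\Xi$ vanishes. We may assume that $W$ is so small that all our rays end in this part of $Z$.

Apply Lemma \ref{lem:schroeder} to all the $y_j$, with common $k_0$, $t_0$ and $D$. In the coordinates $\zeta_j=Q_j^{-1}(y_j)$, the map $(\zeta_j)\mapsto(\zeta_j/\rho_j)$ sends the ray into itself. By (M), it preserves the germ of $Z'$ at the landing point. Since all coefficients in the equation of the tangent hyperplane are non-zero, $\rho_1=\dots=\rho_m$. A smooth germ invariant under a contracting homothety is linear. So near the landing point $Z'$ is given by
\begin{gather}
\sum_{j=1}^m\alpha_jQ_j^{-1}(y_j)=0,\qquad\alpha_j\in\bC^*.\label{eq:linear}
\end{gather}

If $m=2$, then $\eta_1$ and $\eta_2$ are proportional. So $(f^{k_0}(y_1),f^{k_0}(y_2))$ shares a germ with an entire curve $(P_1(b\zeta),P_2(\zeta))$. By Lemma \ref{lem:algebraic}, $(y_1,y_2)$ lies in a special curve. This contradicts the freeness of $X$.

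If $m\ge3$, differentiating \eqref{eq:linear} gives
\begin{gather*}
\frac{(Q_2^{-1})''}{(Q_2^{-1})'}(y_2)=\partial_2\log\frac{\partial_2\Xi}{\partial_3\Xi}.
\end{gather*}
The right side is holomorphic on the whole polydisk, depends only on $y_2$, and does not involve $t_0$. So, as $t_0$ varies, the germs $Q_2^{-1}$ are affine functions of one holomorphic function on a fixed disk.

Choose two values of $t_0$ that give distinct periodic points in the second coordinate. Since $f^{k_0}=P_2\circ Q_2^{-1}$, their Poincar\'e functions differ by an affine change of variable. Thus $G\circ P_2$ is multiplied by a constant under each of two expanding affine maps with distinct fixed points. Their commutator is a non-trivial translation preserving $G\circ P_2$, and conjugating it gives arbitrarily small ones. The closed group of periods of $G\circ P_2$ therefore contains a real line, and $P_2^{-1}(K)$ is a union of lines. Since $P_2$ omits at most one value, at most one component of $K$ is a point. This contradicts Step 1 and completes the proof.
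\end{proof}

\end{document}
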